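\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{Lcor}[Lthm]{Corollary}
\newtheorem{Lprop}[Lthm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}

\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\O{{\mathcal O}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\rul}{irr_{rul}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Spec}{Spec}

\title{Fano hypersurfaces with nearly maximal degrees of irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $X\subset\P^{n+1}$ be a very general complex hypersurface of degree $d$. Koll\'ar \cite{Kollar} showed that $X$ is not ruled once $d$ exceeds roughly $2n/3$. Totaro \cite{Totaro} proved stable irrationality in a similar range, and Schreieder \cite{Schreieder} lowered the threshold to $\log_2n+2$. Recent work of Hotchkiss \cite{Hotchkiss} and of B\"ohning, von Bothmer, Pirutka, and Zhang \cite{BBPZ} gives stable irrationality for all $d\ge4$.

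A quantitative version of these questions asks for the \textit{degree of irrationality} $\irr(X)$, the least degree of a dominant rational map $X\dashrightarrow\P^n$. Allowing any ruled $n$-fold as the target gives an invariant $\rul(X)$, and projection from a point of $X$ shows that
\[
\rul(X)\le\irr(X)\le d-1.
\]
Bastianelli, De Poi, Ein, Lazarsfeld, and Ullery \cite{BDELU} proved that $\irr(X)=d-1$ for $d\ge 2n+1$. In the Fano range $d\le n+1$, the first unbounded estimate is due to Chen and Stapleton \cite{CS}: if $d\ge n+1-\frac14\sqrt{n+2}$, then $\rul(X)\ge\frac14\sqrt{n+2}$. Fiammengo \cite{Fiammengo} has sharpened their argument to
\[
\rul(X)\ge\max_{p\le d\text{ prime}}\min\{p,\ (p+1)\lfloor d/p\rfloor-n\}.
\]
For Fano hypersurfaces the right hand side is at most $\sqrt d+1$, and it gives no information when $d\le 2n/3$.

Our main result leaves only three possible values for $\irr(X)$, as soon as the degree is larger than a multiple of the logarithm of the dimension.

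\begin{Lthm}\label{Main}
Let $X$ be a very general complex hypersurface of dimension $n\ge12$ and degree $d\ge30\log_2n+170$. Then
\[
d-3\le\rul(X)\le\irr(X)\le d-1.
\]
\end{Lthm}

\noindent (For $n\le 11$ these degrees are covered by \cite{BDELU}.) In particular, for fixed Fano index $i$ and large $n$, the lower bound $\frac14\sqrt n$ of \cite{CS} becomes $n-i-1$. In one congruence class we can do better.

\begin{Lthm}\label{ModEight}
In the setting of Theorem~\ref{Main}, if $d\equiv2\pmod 8$ then $\rul(X)\ge d-2$.
\end{Lthm}

\noindent The proof also applies to hypersurfaces with a node, where it gives the exact value.

\begin{Lcor}\label{Nodal}
For $n$ and $d$ as in Theorem~\ref{ModEight}, a very general singular complex hypersurface $X'$ of dimension $n$ and degree $d$ has $\irr(X')=d-2$.
\end{Lcor}

\noindent We expect that $\irr(X)=d-1$ throughout Theorem~\ref{Main}, but we do not prove this; see Remark~\ref{Limit}.

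Like Koll\'ar and Chen--Stapleton, we specialize to a variety in positive characteristic which carries differential forms. In \cite{CS} and \cite{Fiammengo} the characteristic has to exceed the degree of the map, so that the map is separable. Here the characteristic is always $2$, and inseparable maps are allowed. We construct hypersurfaces $Y$ on which every map of degree at most $d$ to a ruled variety has collinear fibers. The strategy of proving collinearity and then studying the resulting family of lines comes from Bastianelli--Cortini--De Poi \cite{BCD} and from \cite{BDELU}. Those papers control the remaining intersection points of a line with the hypersurface through the scarcity of curves of low gonality, and this is unavailable on a Fano variety. Our substitute is a divisibility property of families of secant lines (Theorem~\ref{Divisible}), together with the following consequence.

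\begin{Lprop}\label{Irreducible}
Let $V\subset\P^{n+1}$, $n\ge2$, be an integral hypersurface over an algebraically closed field $k$ of positive characteristic. Let $h$ be a form of degree $a\ge4$ whose coefficients are algebraically independent over a field of definition of $V$. If $\ell$ is a line defined over $k(V)$ which passes through the generic point of $V$, then $h|_\ell$ has an irreducible factor of degree at least $a-1$.
\end{Lprop}

Proposition~\ref{Irreducible} is proved in \S1. The hypersurfaces $Y$ are studied in \S2, and \S3 contains the proofs of the remaining statements. From now on, $k$ is an algebraically closed field of countably infinite transcendence degree over $\F_p$, and $k'=\overline{k(t)}$ is another field of the same kind. The coordinates on $\P^{n+1}$ are $w_0,\dots,w_{n+1}$. A homogeneous form is \textit{generic over} a subfield $k_0$ if its coefficients are algebraically independent over $k_0$, and \textit{generic} if this holds for $k_0=\F_p$. If $k_0\subset k$ has finite transcendence degree, then a form over $k$ and a form of the same degree over $k'$, both generic over $k_0$, correspond under some $k_0$-isomorphism $k\cong k'$.

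\section{Lines through a generic point}

In this section we study how a generic form can factor on a line, and deduce Proposition~\ref{Irreducible}.

\begin{definition}
Let $V$ be $\P^{n+1}$ or an integral hypersurface in it. A form $F$ is \textit{$e$-split along $V$ in degree $\nu$} if there are a field extension $M/k(V)$ of degree $\nu$, a line $\ell\subset\P^{n+1}_M$ through the $M$-point given by the generic point of $V$, and an effective divisor of degree $e$ on $\ell$ which is contained in the scheme $\{F=0\}$. When $\nu=1$ we omit the degree.
\end{definition}

\begin{lem}\label{SplitSpec}
Let $F_t$ and $G_t$ be forms with coefficients in $k[t]$, with $G_t$ irreducible over $k'$ and $G_0\neq0$. Put $V_t=\{G_t=0\}$, and let $V_0$ be a component of multiplicity one of $\{G_0=0\}$. If $F_t$ is $e$-split along $V_t$ over $k'$ in odd degree $\nu$, then $F_0$ is $e$-split along $V_0$ in some odd degree $\nu_0\le\nu$. The same holds with $V_t=V_0=\P^{n+1}$.
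\end{lem}

\begin{proof}
The extension, the line and the divisor descend to $k(T)$, where $T$ is a smooth curve finite over the $t$-line. Write $M$ for the descended extension, and choose a point of $T$ over $t=0$. In the total space of the family $V_t$ over $T$, the local ring at the generic point of $V_0$ is a DVR with residue field $k(V_0)$. Its integral closure in $M$ is finite, so $\nu$ is the sum of the residue degrees weighted by the ramification indices. Hence one residue degree $\nu_0$ is odd. At the corresponding prime, the line and the divisor specialize by properness, and the two incidence conditions are closed.
\end{proof}

Let $H=\{h=0\}\subset\P^{n+1}$, where $n\ge1$ and $h$ is generic of degree $a\ge4$. Its primitive $l$-adic cohomology ($l\ne p$) has dimension
\[
\beta=\frac{(a-1)^{n+2}+(-1)^n(a-1)}{a},
\]
which is divisible by $a-1$. We use the theorem that the geometric monodromy of the family of smooth hypersurfaces on this space is Zariski dense in $\mathrm{Sp}(\beta)$ for $n$ odd and in $\mathrm O(\beta)$ for $n$ even (see \cite[\S4.4]{Deligne} and \cite[Thm.~11.4.9]{KS}). It implies that self-correspondences act as scalars, a fact whose complex version is used in \cite{LM}. Let $\eta$ be the hyperplane class, and let $\eta_1,\eta_2$ be its pullbacks to $H\times H$.

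\begin{lem}\label{Corr}
Set $\Theta=\sum_{i=0}^n\eta_1^i\eta_2^{n-i}-\Delta$, where $\Delta$ is the diagonal. Then $a-1$ divides $\gamma\cdot\Theta$ for every $\gamma\in CH_n(H\times H)$.
\end{lem}

\begin{proof}
The cycle $\gamma$ is defined over a finitely generated field, so its action on cohomology commutes with a subgroup of finite index in the monodromy group. This subgroup fixes the classes $\eta^i$ and acts absolutely irreducibly on the primitive cohomology. Thus $\gamma$ acts on $\eta^i$ by a scalar $\lambda_i$, and on the primitive cohomology by a scalar $\lambda$. For every $j\ge1$, the iterate $\gamma^{\circ j}$ satisfies
\[
\gamma^{\circ j}\cdot\eta_1^i\eta_2^{n-i}=a\lambda_i^j,\qquad
\gamma^{\circ j}\cdot\Delta=\sum_{i=0}^n\lambda_i^j+(-1)^n\beta\lambda^j.
\]
These numbers are integers for all $j$. The first formula therefore shows that the $\lambda_i$ are integers, and then the second shows that $\lambda$ is one. Finally,
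\[
\gamma\cdot\Theta=(a-1)\sum_{i=0}^n\lambda_i-(-1)^n\beta\lambda.\qedhere
\]
\end{proof}

\begin{thm}\label{Divisible}
Let $n\ge2$, and let $V$ be $\P^{n+1}$ or a coordinate hyperplane. If a generic form $h$ of degree $a\ge4$ is $e$-split along $V$ in degree $\nu$, then $a-1$ divides $\nu e(e-1)$.
\end{thm}

\begin{proof}
The first two paragraphs are valid for all $n\ge1$. Let $\pi\colon Z\to H\times H$ be the blow-up of the diagonal. It parametrizes triples $(x_1,x_2,\ell)$ where $\ell$ is a line and the divisor $x_1+x_2$ on $\ell$ is contained in $H$. Let $\mathcal S\subset\O_Z^{n+2}$ be the tautological bundle of rank two, with quotient $\mathcal Q$. Away from the diagonal $\mathcal S=\O(-\eta_1)\oplus\O(-\eta_2)$, so $\pi_*c_n(\mathcal Q)-\Theta$ is a multiple of $\Delta$. Both $\pi_*c_n(\mathcal Q)$ and $\Theta$ have degree $a-1$ on $\{x\}\times H$, the former because projection from $x\in H$ has degree $a-1$. Hence $\pi_*c_n(\mathcal Q)=\Theta$. On the exceptional divisor, $dh$ gives a surjection $\mathcal Q\to\O((a-1)\eta_1)$, so $c_n(\mathcal Q)$ is divisible by $a-1$ there. Now $CH_n(Z)$ is generated by $\pi^*CH_n(H\times H)$ and by cycles on the exceptional divisor. By Lemma~\ref{Corr}, the degree of $c_n(\mathcal Q)$ on any $n$-cycle is divisible by $a-1$.

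Let $\rho\colon R_H\to Z$ be the universal line, let $o\colon R_H\to\P^{n+1}$ be the evaluation map, and put $\xi=c_1(o^*\O(1))$. Every class in $CH_{n+1}(R_H)$ has the form $\rho^*\alpha+\xi\cdot\rho^*\alpha'$. Since $\xi^{n+2}=0$ and $\rho_*\xi^{n+1}=c_n(\mathcal Q)$, we get
\[
\xi^{n+1}\cdot\Gamma\equiv0\pmod{a-1}\quad\text{for all }\Gamma\in CH_{n+1}(R_H).\tag{$*$}
\]

We claim that if a subvariety $\Gamma\subset R_H$ maps generically finitely onto $V$, then its degree over $V$ is divisible by $a-1$. For $V=\P^{n+1}$ this is $(*)$. Let $V$ be a hyperplane. Then $H\cap V$ is generic in $V$, and $R_{H\cap V}\subset R_H$ is the locus where $\ell\subset V$. If $\Gamma\subset R_{H\cap V}$, apply $(*)$ to $H\cap V$. Otherwise $\Gamma$ is a rational section of $\widetilde\Gamma=\rho^{-1}\rho(\Gamma)\to\rho(\Gamma)$, and $o^*V$ cuts out on $\widetilde\Gamma$ a cycle $\Gamma+\Gamma'$ with $\Gamma'$ supported on $R_{H\cap V}$. The degree in question is $\xi^n\cdot\Gamma=\xi^{n+1}\cdot\widetilde\Gamma-\xi^n\cdot\Gamma'$, and $(*)$ applies to both terms.

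Now let $D\subset\ell\cap H$ be a divisor of degree $e$ over $M$ as in the definition. On $\ell\times_MD$, subtracting the diagonal section from the relative Cartier divisor $D\times_MD$ leaves a relative effective divisor of degree $e-1$ over $D$. This is a scheme of length $\nu e(e-1)$ over $k(V)$, and it maps to the fiber of $o$ over the generic point of $V$. By the claim, each of its points has degree divisible by $a-1$ over $k(V)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Irreducible}]
A counterexample would be defined over a finitely generated field, so we may take $k$ as in our conventions. We show that $h$ is not $e$-split along $V$ for $2\le e\le a-2$. This suffices, because a binary form of degree $a\ge4$ whose irreducible factors all have degree at most $a-2$ has a factor with degree in this range.

First let $V=\{w_1=0\}$. We use induction on $a$, the assertion being empty for $a=3$. Suppose that $h$ is $e$-split. Passing to the residual divisor, it is also $(a-e)$-split. Theorem~\ref{Divisible} shows that it is not $2$-split, so $3\le e\le a-3$. Let $h'$ be generic of degree $a-1$. The form $w_0h'+th$ over $k'$ is generic, hence $e$-split, and so is $w_0h'$ by Lemma~\ref{SplitSpec}. Then $h'$ is $e$-split or $(e-1)$-split, contrary to the inductive hypothesis.

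In general, let $V=\{G=0\}$ be defined over an algebraically closed field $k_0$ of finite transcendence degree over which $h$ is generic. Choose coordinates over $k_0$ so that $V$ is smooth at $[1:0:\dots:0]$ with tangent hyperplane $w_1=0$. Put
\[
G_t=t^{-1}G(w_0,tw_1,\dots,tw_{n+1}),
\]
so that $G_0$ is a nonzero multiple of $w_0^{\deg G-1}w_1$. In the coordinates $(w_0,tw_1,\dots,tw_{n+1})$, the form $h$ is still generic over $k_0$. So if $h$ is $e$-split along $V$, it is also $e$-split along $\{G_t=0\}$ over $k'$. Lemma~\ref{SplitSpec} now reduces us to the case of a hyperplane.
\end{proof}

\section{Maps of low degree have collinear fibers}

From here on $k$ has characteristic $2$. We introduce the hypersurfaces that will serve as special fibers, and describe their maps to ruled varieties. Call a field \textit{ruled} if it has the form $K(u)$, with $K$ finitely generated over $k$ and $u$ transcendental over $K$. Thus $\rul(Y)$ is the least index of a ruled subfield of $k(Y)$. For an irreducible form $F$ of degree $d$, define its \textit{defect} by
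\[
\df(F)=d-\rul(\{F=0\})\ge0.
\]

A \textit{frame} is a sequence $z=(z_0,\dots,z_r)$ of forms of positive degree with $dz_0\wedge\dots\wedge dz_r\ne0$. The products $z^I=\prod_{i\in I}z_i$ are then linearly independent over the squares. Put
\[
|z|=\sum_{i=0}^r\deg z_i,\qquad c(z,d)=|z|+2+\lfloor\log_2d\rfloor.
\]
Let $S(z,d)$ be the space of forms of degree $d$ of the shape
\[
F=\sum_{I\subset\{0,\dots,r\}}z^Ih_I^2.
\]
Separating the terms with $0\in I$, we write $F=A+z_0B$. Multiplying out gives
\[
AB=\sum_{J\subset\{1,\dots,r\}}z^Ju_J^2,
\]
where the $u_J$ are forms depending polynomially on the $h_I$.

\begin{definition}
A form $F\in S(z,d)$ is \textit{$z$-admissible} if $d\ge2c(z,d)$, $F$ is irreducible, and the $u_J$ have no common zero in $\P^{n+1}$.
\end{definition}

Admissibility is an open condition on the $h_I$, invariant under scaling. Consequently, if $F_1$ is $z$-admissible and $F_0\in S(z,d)$ is arbitrary, then $F_0+tF_1$ is $z$-admissible over $k'$.

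\begin{construction}\label{Exist}
Let $n\ge12$ and $s=\lceil\log_2(n+2)\rceil+1$, so that $2s+2\le n$. Take $z=(w_0,\dots,w_{2s})$ and $d\ge2c(z,d)$. We check that a general member of $S(z,d)$ is admissible. According to the parity of $d$, this space contains one of the irreducible forms $w_0w_n^{d-1}+w_1w_{n+1}^{d-1}$ and $w_0w_1w_n^{d-2}+w_{n+1}^d$. For the other open condition, take
\[
A=\sum_{\substack{I\subset\{1,\dots,s\}\\ \#I\equiv d\ (2)}}w^Ia_I^2,\qquad
B=\sum_{\substack{J\subset\{s+1,\dots,2s\}\\ \#J\equiv d-1\ (2)}}w^Jb_J^2.
\]
Each sum has $2^{s-1}\ge n+2$ terms, so the $a_I$ can be chosen without a common zero, and so can the $b_J$. Then the forms $u_{I\cup J}=a_Ib_J$ have no common zero. As with the Pfister forms in \cite{Schreieder}, the logarithm comes from counting squarefree monomials.
\end{construction}

The next lemma is a Cayley--Bacharach property. The passage from differential forms to the canonical bundle of a fiber follows \cite[\S4]{CCJS}, where the fiber is assumed smooth. Ours may even be geometrically nonreduced. For a subspace $U$ of a field, $U^j$ denotes the span of the $j$-fold products of elements of $U$.

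\begin{lem}\label{CB}
Let $F$ be $z$-admissible of degree $d$, and put $Y=\{F=0\}$ and $m=d-c(z,d)$. Let $E$ be a finite separable extension of $k(Y)$, and let $L=K(u)\subset E$ be a ruled subfield of index at most $d$. If $U\subset E$ is the $L$-span of the functions $w_i/w_0$, then $U^m\ne E$.
\end{lem}

\begin{proof}
Let $C$ be the regular projective curve over $K$ with function field $E$. It comes with a morphism $C\to Y$. Put $\widehat E=E(w_0)$, a finite separable extension of the function field $k(Y)(w_0)$ of the affine cone over $Y$. For a closed point $y\in C$, choose a coordinate $w_j$ which does not vanish at its image, and let $\O_y\subset\widehat E$ be the localization of $\O_{C,y}[w_j]$ at the prime generated by $\mathfrak m_y$. This DVR is a localization of a smooth $k$-algebra. It contains $K$ and all the $w_i$, and by admissibility some $u_J$ is a unit in it.

On affine space we have
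\[
dF\wedge dz_1\wedge\dots\wedge dz_r=B\,dz_0\wedge\dots\wedge dz_r.
\]
Both factors on the right are nonzero and have polynomial coefficients of degree less than $d$, so neither vanishes identically along $F=0$. Therefore
\[
\omega=\frac{dz_1\wedge\dots\wedge dz_r}{B}\in\Omega^r_{\widehat E/k}
\]
is defined and nonzero. We claim that it is regular at each $\O_y$. Recall that the Cartier operator $\mathcal C$ takes closed regular forms to regular forms \cite[Thm.~7.2]{Katz}. It kills exact forms, respects sums and wedge products, and satisfies $\mathcal C(f^2\alpha)=f\mathcal C(\alpha)$ and $\mathcal C(f\,df)=df$. In $\widehat E$ we have
\[
z_0=AB/B^2=\sum_Jz^J(u_J/B)^2.
\]
For $I\subsetneq\{1,\dots,r\}$, the form $z^Idz_1\wedge\dots\wedge dz_r$ is exact. So if $J'$ is the complement of $J$ in $\{1,\dots,r\}$, the regular form $z_0z^{J'}dz_1\wedge\dots\wedge dz_r$ is closed, and
\[
\mathcal C\big(z_0z^{J'}dz_1\wedge\dots\wedge dz_r\big)=u_J\,\omega.
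\]
Taking $u_J$ to be a unit proves the claim.

Next, $2^{\dim\Omega_{E/L}}$ is the degree of $E$ over the field generated by $L$ and the squares, which is at most $d$. Hence $\dim\Omega_{\widehat E/K}\le2+\lfloor\log_2d\rfloor$. By separability the $dw_i$ span $\Omega_{\widehat E/k}$. We can therefore complete $dz_1,\dots,dz_r$ to a basis of $\Omega_{\widehat E/k}$, using differentials of elements of $K$ and at most $2+\lfloor\log_2d\rfloor$ of the $dw_i$. Wedging $\omega$ with these gives a nonzero $(n+1)$-form $\theta$, regular at every $\O_y$. Under scaling of the coordinates $\omega$ has weight $|z|-d$, so $\theta$ has weight at most $-m$. After multiplying by a power of $w_0$, we may assume that the weight is exactly $-m$.

If $G$ is a form of degree $m$, then $G\theta$ has weight zero, so $G\theta=\theta_G\wedge dw_0/w_0$ with $\theta_G\in\Omega^n_{E/k}$. In this formula $dw_0/w_0$ can be replaced by any $dw_j/w_j$, which shows that $\theta_G$ is regular on $C$. The line bundle $\Omega^n_{C/k}$ is isomorphic to the dualizing sheaf $\omega_{C/K}$. Indeed, for an embedding $C\subset\P^N_K$ both schemes are essentially smooth over $k$, so the conormal sequence over $k$ is exact, and we take determinants. We have thus found a nonzero rational section $\sigma=\theta_{w_0^m}$ of $\omega_{C/K}$ such that $(G/w_0^m)\sigma$ is regular for all $G$.

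Finally, let $D\subset C_L$ be the fiber of $u\colon C_L\to\P^1_L$ over the $L$-point $u$. Then $D=\Spec E$, and it maps to the generic point of $C$. If $U^m=E$, the restriction $H^0(\omega_{C_L})\to H^0(\omega_{C_L}|_D)$ is surjective. By Serre duality this says that $H^0(\O_{C_L})=H^0(\O_{C_L}(D))$. That is impossible, since $D$ is a nonzero divisor in a base point free pencil.
\end{proof}

We also need a version for closed points, possibly inseparable, of the familiar fact that small Cayley--Bacharach sets are collinear (compare \cite{BCD}).

\begin{lem}\label{Field}
Let $E/L$ be a field extension of degree $\delta$, generated by an $L$-subspace $U$ containing $1$. If $U^m\ne E$, then $\delta\ge m+2$. If moreover $\delta\le2m+1$, then $\dim_LU=2$.
\end{lem}

\begin{proof}
Put $N_j=U^j/U^{j-1}$, with $N_0=L$. The graded algebra $\bigoplus N_j$ is generated by $N_1$ and has dimension $\delta$. By hypothesis $N_0,\dots,N_{m+1}$ are nonzero, so $\delta\ge m+2$. If $\delta\le2m+1$, then $\dim N_j=1$ for some $1\le j\le m$. Write a generator of $N_j$ as $xy$, with $x\in N_1$ and $y\in N_{j-1}$. Then $N_{j+1}=xyN_1\subset xN_j$, so multiplication by $x$ is injective on $N_j$.

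Suppose that $\dim N_1\ge2$. There is a nonzero $v\in N_1$ with $vy=0$. Then $xvN_{j-1}\subset vN_j=0$, and hence $vN_{j-1}=0$. A lift $\tilde v\in U\setminus L$ of $v$ therefore preserves both $U^{j-1}$ and $U^j$. This makes the one-dimensional $L$-space $N_j$ a vector space over the larger field $L(\tilde v)$, a contradiction.
\end{proof}

If $L\subset k(Y)$ is a ruled subfield of index $\delta$, the generic point of $Y$ defines a closed point $D=\Spec k(Y)$ of degree $\delta$ on $Y_L\subset\P^{n+1}_L$. It is the generic fiber of the corresponding rational map.

\begin{thm}\label{Collinear}
Let $F$ be $z$-admissible of degree $d$, and put $Y=\{F=0\}$ and $e=\df(F)$.
\begin{enumerate}
\item We have $e\le c(z,d)-2$.
\item No line over $k(Y)$ through the generic point of $Y$ is contained in $Y$.
\item If $L\subset k(Y)$ is a ruled subfield of index $d-e$, then $D$ lies on a line $\ell\subset\P^{n+1}_L$, and $Y\cap\ell=D+D'$ with $D'$ effective of degree $e$.
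\item $F$ is $e$-split along $\P^{n+1}$ in some odd degree.
\end{enumerate}
\end{thm}

\begin{proof}
Put $m=d-c(z,d)\ge d/2$. Lemmas~\ref{CB} and~\ref{Field}, applied with $E=k(Y)$, give (1) and the existence of $\ell$. Applied with $E=L$, Lemma~\ref{CB} shows that no ruled $n$-fold dominates $Y$ separably.

A line as in (2) would spread out to a family of lines $\ell_y\subset Y$ through the points $y$ of a smooth open subset of $Y$. Fix such a $y$ and a hyperplane through $y$ not containing $\ell_y$. It cuts out a divisor on $Y$ which is smooth at $y$ and transverse to $\ell_y$. The lines through the points of this divisor near $y$ form a ruled $n$-fold whose map to $Y$ is \'etale at $y\in\ell_y$. This contradiction proves (2), and (3) follows.

For (4), choose a normal projective model $W$ of $L$ on which $\ell$ defines a morphism to the Grassmannian. Let $P\to W$ be the family of lines and $\mu\colon P\to\P^{n+1}$ the evaluation map. The image of $\mu$ strictly contains $Y$, so $\mu$ is surjective, of some degree $\nu$. The divisor $D'$, taken over $k(P)$, shows that $F$ is $e$-split in degree $\nu$.

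We compute $\nu$ modulo $2$ from $\mu_*\mu^*Y=\nu Y$. Since $\deg D\ge m+2>e$, the closure of $D$ has multiplicity one in $\mu^*Y$, and it maps birationally to $Y$. Let $Y'$ be another component of $\mu^*Y$ which dominates $Y$. If $Y'$ does not dominate $W$, then it is ruled. If it does, then $k(Y')$ is the residue field of a point of $D'$, so it is generated over $L$ by the $w_i/w_0$ and has degree at most $e<m+2$. In either case Lemmas~\ref{CB} and~\ref{Field} show that $Y'\to Y$ is inseparable, and so has even degree. Hence $\nu$ is odd.
\end{proof}

\section{Irrationality of very general hypersurfaces}

We now produce admissible forms of defect at most $3$ and lift them to $\C$. We need the specialization theorem of Chen and Stapleton \cite[Thm.~1.1]{CS} in a form which keeps track of the subfield. It follows from the ruled residue theorem \cite{Ohm}: if the residue field of a valuation on $K(u)$ is transcendental over the residue field of $K$, then it is a simple transcendental extension of a finite extension of the latter.

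\begin{lem}\label{RuledSpec}
Let $R$ be a valuation ring with algebraically closed fraction field $\Omega$ and residue field $k$. Let $F$ be a form over $R$ with nonzero reduction, defining an integral hypersurface $Y$ over $\Omega$, and let $Y_0$ be a component of multiplicity one of its reduction. The local ring $\O$ of $\{F=0\}\subset\P^{n+1}_R$ at the generic point of $Y_0$ is a valuation ring. If $L\subset\Omega(Y)$ is ruled over $\Omega$ and has index $\delta$, then the residue field $L_0$ of $\O\cap L$ is a ruled subfield of $k(Y_0)$ of index at most $\delta$. In particular $\rul(Y_0)\le\rul(Y)$.
\end{lem}

\begin{proof}
At the point in question the hypersurface is \'etale over $\mathbb A^n_R$. So $\O$ is a localization of an \'etale algebra over the ring of the Gauss valuation, and is itself a valuation ring. The residue degree $[k(Y_0):L_0]$ is at most $\delta$, so $L_0$ has transcendence degree $n$ over $k$. If $L=K(u)$, the residue field of $K$ has transcendence degree at most $n-1$ over $k$, and the ruled residue theorem applies.
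\end{proof}

Specializing to $t=\infty$, we see that
\[
\df(F_0+tF_1)\le\df(F_1)\tag{$**$}
\]
whenever $F_1$ is $z$-admissible and $F_0\in S(z,d)$. The next two lemmas improve on this for two choices of $F_0$.

\begin{lem}\label{Square}
Let $q\ge4$ be a power of $2$, and let $F_1$ be $z$-admissible of degree $d\equiv2\pmod{2q}$, with $\df(F_1)<q$. If $h$ is generic of degree $d/2$, then $h^2+tF_1$ is $z$-admissible over $k'$ and has defect at most $2$.
\end{lem}

\begin{proof}
Admissibility holds because $h^2\in S(z,d)$. Let $e$ be the defect, so $e<q$ by $(**)$. By Theorem~\ref{Collinear}(4) and Lemma~\ref{SplitSpec}, $h^2$ is $e$-split along $\P^{n+1}$ in some odd degree $\nu$. If a binary form of degree $e$ divides $(h|_\ell)^2$, its greatest common divisor with $h|_\ell$ has degree $e'$ with $e/2\le e'\le e$. By Theorem~\ref{Divisible}, $d/2-1$ divides $\nu e'(e'-1)$, and therefore $q$ divides $e'(e'-1)$. As $q$ is a prime power and $e'<q$, we get $e'\le1$ and $e\le2$.
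\end{proof}

\begin{lem}\label{Product}
Let $F_1$ and $F_2$ be $z$-admissible of degrees $d$ and $b=d-a$, where $a\ge4$ and $\df(F_1)\le a-2$. Let $g$ be a form of degree $a$ which is generic over the field generated by the coefficients of $F_2$. Assume that $z^+=(z_0,\dots,z_r,g)$ is a frame and that $d\ge2c(z^+,d)$. Then $F=gF_2+tF_1$ is $z^+$-admissible over $k'$, and
\[
\df(F)\le\df(F_2)+1.
\]
\end{lem}

\begin{proof}
The form $F_1$ is $z^+$-admissible and $gF_2\in S(z^+,d)$, so $F$ is admissible. Put $Y=\{F=0\}$ and $e=\df(F)$. By $(**)$ we have $e\le a-2$. Take $L$ and $\ell$ as in Theorem~\ref{Collinear}(3), and write $F|_\ell=ff'$, where $f$ defines $D$ and $\deg f'=e$.

Extend the $t$-adic valuation to $k'$, and apply Lemma~\ref{RuledSpec} to the component $Y_0=\{F_2=0\}$. We obtain a ruled subfield $L_0\subset k(Y_0)$, whose index $\delta_0$ is at least $b-\df(F_2)$. The line $\ell$ extends to a line over $\O\cap L$, with reduction $\ell_0$. Scale $f$ to have integral coefficients and nonzero reduction. Then $f'$ is integral by Gauss's lemma, and
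\[
(gF_2)|_{\ell_0}=f_0f_0'.
\]
The generic point of $Y$ specializes to the generic point $x_0$ of $Y_0$, so $x_0$ lies on $\ell_0$ and $f_0(x_0)=0$. Now $g(x_0)\ne0$, and $F_2|_{\ell_0}\ne0$ by Theorem~\ref{Collinear}(2). Hence the displayed form is nonzero.

The irreducible form over $L_0$ vanishing at $x_0$ has degree $\delta_0$, and it divides both $f_0$ and $F_2|_{\ell_0}$. Cancelling it, we find that $f_0'$ divides the product of $g|_{\ell_0}$ with a nonzero form of degree $b-\delta_0\le\df(F_2)$. By Proposition~\ref{Irreducible}, $g|_{\ell_0}$ has an irreducible factor of degree at least $a-1$ over $k(Y_0)$. This factor cannot divide $f_0'$, which has degree $e\le a-2$. Therefore $e\le\df(F_2)+1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Main} and~\ref{ModEight}]
Let $z$ be the frame of Construction~\ref{Exist}, and put
\[
c=c(z,d)=2\lceil\log_2(n+2)\rceil+\lfloor\log_2d\rfloor+5.
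\]
The hypotheses give $\lceil\log_2(n+2)\rceil\le\log_2n+\frac54$ and $d\ge277$, and the latter implies $12\log_2d\le d/5+43$. Thus
\[
12c\le24\log_2n+133+d/5\le d.
\]
Choose a power of two $q$ with $c\le q<2c$, and then an integer $a$ with $c\le a<c+2q$ such that $b=d-a\equiv2\pmod{2q}$. Note that $a<5c$ and $b>2c$.

By Construction~\ref{Exist} and Theorem~\ref{Collinear}(1), there is a $z$-admissible form of degree $b$ with defect at most $c-2<q$. After replacing $k$ by $k'$, Lemma~\ref{Square} gives a $z$-admissible form $F_2$ of degree $b$ with $\df(F_2)\le2$. Over this new field, choose a $z$-admissible form $F_1$ of degree $d$; its defect is at most $c-2\le a-2$. Choose $g$ as in Lemma~\ref{Product}. Then $z^+$ is a frame because $\partial g/\partial w_{n+1}\ne0$, and $2c(z^+,d)=2(c+a)\le d$. Enlarging the field again, we obtain a $z^+$-admissible form $F$ of degree $d$ with
\[
\df(F)\le3.
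\]
If $d\equiv2\pmod8$, one more application of Lemma~\ref{Square}, with the frame $z^+$ and $q=4$, replaces $F$ by a $z^+$-admissible form with $\df(F)\le2$.

It remains to lift $F$. Its ground field $k$ is countable, so the algebraic closure of the fraction field of the Witt ring $W(k)$ is isomorphic to $\C$. Thus $\C$ has a valuation ring $R$ with residue field $k$. Every residue class in $R$ is uncountable, so $F$ lifts to a form whose coefficients are algebraically independent over $\Q$. By Lemma~\ref{RuledSpec}, the resulting hypersurface $X$ has $\rul(X)\ge d-\df(F)$. A very general hypersurface is conjugate to $X$ under an automorphism of $\C$, and so satisfies the same bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Nodal}]
Let $F$ be the form of defect at most $2$ constructed above. The frame $z^+$ has $2s+2$ members $z_i$, and $dF=\sum G_i\,dz_i$ for forms $G_i$ of positive degree. As $2s+3\le n+1$, the forms $F$ and $G_i$ have a common zero, which is a singular point of $\{F=0\}$. Move it to $[1:0:\dots:0]$. Now lift $F$ so that the coefficients of $w_0^d$ and of the $w_0^{d-1}w_i$ remain zero, and the others are algebraically independent over $\Q$. A very general singular hypersurface $X'$ is projectively equivalent to a conjugate of this lift, so $\irr(X')\ge d-2$ by Lemma~\ref{RuledSpec}. Projection from its double point has degree $d-2$.
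\end{proof}

\begin{remark}
The proofs use only $n\ge12$ and $d\ge12c$. For example, they apply to Fano hypersurfaces of index one in every degree $d\ge372$. We have not tried to optimize the constants in this range.
\end{remark}

\begin{remark}\label{Limit}
Every singular integral hypersurface $Y$ of degree $d\ge3$ has $\rul(Y)\le d-2$: either it is a cone, or one can project from a singular point. So no argument which bounds $\rul(X)$ from below by $\rul(Y)$, for such a specialization $Y$, can improve Theorem~\ref{ModEight}. Whether $\irr(X)=d-1$ in the Fano range of Theorem~\ref{Main} is left open here, as is the question of whether $d-\irr(X)$ stays bounded when $d$ is small compared with $\log n$.
\end{remark}

\end{document}
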